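# The second Lyapunov exponent of the Hodge bundle tends to 1/2 in large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kontsevich and Zorich conjectured in 1997 that the second Lyapunov exponent of a non-hyperelliptic component of a stratum of Abelian differentials tends to $1/2$ as the genus $g$ grows. We prove this with a polynomial rate, uniformly over all such components. The same estimate holds for $\lambda_k$ whenever $2\le k\le g^c$.

## 1. Introduction

Let $\mathcal C$ be a connected component of a stratum of Abelian differentials of genus $g$. For the Teichmüller flow with the Masur–Veech measure, the Hodge bundle has positive Lyapunov exponents $1=\lambda_1>\lambda_2>\dots>\lambda_g>0$ [Fo, AV]. Their sum is known [KZ, EKZ]. Individual exponents can be computed when the bundle splits into small pieces, such as the rank two pieces studied by Kappes [Ka]. These methods do not apply to strata of large genus. The exponent $\lambda_2$ is of particular interest, because it governs the error term in the ergodic theorem for interval exchanges and translation flows [Zo, Fo].

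Kontsevich and Zorich [KZ, §10] conjectured that, as $g\to\infty$, $\lambda_2\to1$ for hyperelliptic components and $\lambda_2\to1/2$ for all others. The hyperelliptic case follows from the work of Yu [Yu] and Eskin–Kontsevich–Möller–Zorich [EKMZ]. For the other components, the sum formula gives $\liminf\lambda_2\ge1/6$, and $\liminf\lambda_2\ge1/4$ for principal strata. To my knowledge no upper bound below $1$, uniform in the genus, was known. Rajabzadeh and Safaee [RS] obtained $\limsup\lambda_2\le1/2$ for a particular sequence of invariant submanifolds.

**Theorem.** *There are absolute constants $c,C>0$ such that every non-hyperelliptic component of every stratum of genus $g$ satisfies*
$$|\lambda_k-\tfrac12|\le Cg^{-c}\qquad\text{for }2\le k\le\max(2,g^c).$$

**Outline.** Sections 2–5 describe the first return map to a random horizontal segment. The main tool is a comparison of the Masur–Veech measure with a random graph carrying independent transition probabilities. Section 6 shows that orbits with added noise can be straightened by slightly changing the lengths of the exchanged intervals. This gives decay of correlations for polynomially many steps. Changing the lengths does not move the unstable Oseledets spaces, and Section 7 uses this to compute their growth.

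The surgery in §3 is in the spirit of [Mi]. The time reversal in §§4–5 is Sabot's [Sa]. The cocycles in §7 are truncated versions of Bufetov's [Bu].

**Results used.** We use the positivity and simplicity quoted above, zippered rectangles [Ve], standard properties of the Hodge norm, and the volume asymptotics
$$\operatorname{Vol}\mathcal H(m_1,\dots,m_n)=(4+O(1/g))\prod(m_i+1)^{-1},$$
which are uniform in the partition [Ag, CMSZ]. When there are two spin parities, each carries asymptotically half of the volume [CMSZ, Theorem 1.6]. Hyperelliptic components carry a vanishing proportion [AEZ].

**Conventions.** Put $d=\dim_{\mathbb C}\mathcal C+2$, which is comparable to $g$ and assumed large. Fix $\eta=10^{-3}$ and a sufficiently small $\varepsilon>0$.

- $\Lambda$ is a power of $\log d$. Its exponent may depend on $\varepsilon$ and change from line to line.
- $A\lesssim B$ means $A\le d^{C\varepsilon}B$, with $C$ independent of $\varepsilon$.
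- *Whp* means with probability $1-O(d^{-c})$, where $c>0$ may depend on $\varepsilon$.
- *Negligible* means smaller than every power of $1/d$.

## 2. Random segments

Let $\mu$ be Lebesgue measure in period coordinates on surfaces $X\in\mathcal C$ of all areas. Let $I\subset X$ be the horizontal segment with left endpoint $x$ and length $L$. Let $\mathfrak m$ be the measure $e^{-\operatorname{area}X}d\mu\,dx\,dL$, normalized so that $\mathfrak m(L\le t)=t/d$. Its restriction to $d\le L\le2d$ is a probability measure $\mathbb P$.

Under $\mathbb P$, the law of $X$ is $SL_2(\mathbb R)$-invariant and projects to the Masur–Veech measure. The area lies in $[d/2,2d]$ outside a negligible event. Given $X$, the variables $x$ and $L$ are independent and uniform.

By the volume asymptotics, the unnormalized mass of $\{L\le t\}$ is comparable to $t(d-2)!/z$. Here $z$ is the order of the centralizer of a permutation with cycles of lengths $m_i+1$. The upper bound holds for every stratum, also with marked points.

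The first return map $T:I\to I$ of the vertical flow $\varphi_t$ cuts $X$ into $d$ rectangles, called *letters*, of widths $l_i$ and heights $h_i$. Letter $i$ leaves $I$ along its *top interval* and returns along its *bottom interval*. The orders of these intervals form the *top row* and the *bottom row*. A *cell* is the intersection of an interval of the top row with an interval of the bottom row.

The *diagram* is the directed graph joining each letter to its successor in each row. Present $X$ as a polygon bounded by one broken line above $I$ and one below it. Each edge $e$ of the diagram corresponds to a vertex of the polygon. Let $f_e$ be the distance of that vertex from $I$. Then $f$ is a positive circulation, and $h_i$ is the total flow through $i$. The space of circulations has dimension $d-1$, and the unnormalized measure is $e^{-\sum l_ih_i}\,dl\,df$. All Lebesgue measures are normalized by the integer lattices.

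Call the two rows together with $f$ the *past*. Put $w_i=1/h_i$ and $w=\sum w_i$. Under $\mathfrak m$, pasts have density proportional to $\prod h_i^{-1}$. **Given the past, the $l_i$ are independent exponential variables with means $w_i$.** Markov's inequality gives
$$\mathfrak m(w\le t)\le4t/d.\tag{2.1}$$
So an event of conditional probability at most $p$, on pasts with $w\le t$, has probability at most $4pt/d$.

With probability $1-O(1/d)$,
$$\min f_e\ge d^{-3},\qquad \min l_ih_i\ge d^{-6},\qquad\Big|\sum_{i\in J}l_ih_i-|J|\Big|\le|J|^{1/2}\log^2d\ \text{ for all cells }J.\tag{2.2}$$
For the first bound, a sum of directed cycles gives a circulation with values in $[1,2d]$. Translation by $d^{-3}$ times this circulation multiplies the density by at least $e^{-8/d}$. The other bounds then follow from (2.1) and Bernstein's inequality. We assume (2.2) from now on.

For a set $S$ of letters, let $b(S)$ be its total number of maximal runs in the two rows, and let $\gamma(S)$ be its number of components in the diagram. Each component has a run in each row. So the circulations supported in $S$ form a space of dimension
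$$\dim S=|S|-b(S)+\gamma(S)\le|S|-b(S)/2.\tag{2.3}$$

## 3. A surgery estimate

Close both rows into cycles. Add to $f$ along each cycle an independent uniform constant in $[d^{-10},2d^{-10}]$. This changes the old flows by a relative amount $O(d^{-7})$.

A *closed diagram* is a pair of $d$-cycles $\sigma,\sigma'$. Its *type* is the cycle type of $\rho=\sigma'\sigma^{-1}$, and $z_\rho$ is the order of the centralizer of $\rho$. For our surfaces, $\rho$ has one cycle of length $m_i+1$ for each zero and one $3$-cycle coming from the ends of $I$. In particular it has no fixed points. Since $\min h\le3$, the volume lower bound gives
$$\mathbb P(\mathcal B)\le d^C\frac{z_\rho}{d!}\sum_{\text{diagrams of type }\rho}\int_{\mathcal B\cap\{\min h\le3\}}\prod h_i^{-1}\,df.\tag{3.1}$$

We use the following *ring replacement* for a set with $p$ top runs and $q$ bottom runs.

- Replace the first top run by $a,y_2,\dots,y_q,a'$, and the others by single letters $x_2,\dots,x_p$.
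- Replace the first bottom run by $a',x_2,\dots,x_p,a$, and the others by $y_2,\dots,y_q$.

The edges inside the new set form one directed cycle through its $p+q$ letters. The old boundary flows determine the flow on this ring up to an additive constant. A modification at $O(b)$ places changes $O(b)$ cycles of $\rho$. These cycles have $d^{O(b)}$ possible types and affect $z_\rho$ by a factor $d^{O(b)}$.

**Lemma 3.1.** *For every type $\rho$ on any number $d\ge2$ of letters,*
$$\sum_{\text{diagrams of type }\rho}\int_{\min h\le t}\prod h_i^{-1}\,df\le d^C\,t\,d!/z_\rho.$$

*Proof.* By homogeneity it suffices to treat $\min h\in[1,2]$. Cut both rows at a lowest letter. Regard this letter as a set with two runs in each row, and replace it by a ring with least flow in $[1,2]$.

Insert a new letter just before the first bottom letter in the top row, and just before the first top letter in the bottom row, keeping the flows. This makes the left endpoint of the polygon a regular point. It adds one coordinate, which we supply by adding at most $1/d$ along a directed cycle that changes rows at the new letter. Do the same at the right end.

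We obtain pasts of segments with $w\le d+5$ in $d^{O(1)}$ strata, and we have lost a factor $d^{O(1)}$ in measure. Apply (2.1) and the volume upper bound. ∎

Call a nonempty set $S$ *$\theta$-separated*, where $\theta$ is a power of $2$, if $h\ge\theta$ on $S$, $f\le4\theta$ on its boundary edges, and some letter outside $S$ has $h\le3$.

**Lemma 3.2.** *Let $K\ge1$. The probability that, for some $\theta$, there is a $\theta$-separated set with $s$ letters, $b$ runs and at most $u$ heights below $K\theta$ is at most*
$$d^{Cb}K^{u-b/2}\binom ds^{-1/2}.$$

*Proof.* Let $\gamma\le b/2$ be the number of components of $S$. Form a diagram $G_1$ by replacing each component of $S$ by a ring. Form $G_2$ by replacing all of $S^c$ by one ring. These diagrams and the positions of their rings determine the original diagram. There are $d^{O(b)}$ choices of positions.

Fix the flows on all edges not inside $S$. Let $Y$ be the integral of $\prod_Sh_i^{-1}$ over the remaining flows. Extend these flows to $G_2$ with least ring flow $\theta$. By (2.3), the circulations of $G_2$ modulo those supported in $S$ have dimension $q=2b+1-\gamma$. Choose directed cycles forming a basis of this quotient, and add them with coefficients in $[0,K\theta/(dq)]$.

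This map is injective with Jacobian at least $1$. It multiplies $\prod_Sh_i$ by at most $CK^u$, and the ring heights stay below $CbK\theta$. Let $z_1,z_2$ be the centralizer orders of the unaffected cycles of $\rho$ in $S^c$ and in $S$. Summing over all $G_2$ with these cycles prescribed, Lemma 3.1 gives
$$\sum Y\le d^{Cb}K^u(K\theta)^{b+1-q}\frac{s!}{z_2}=d^{Cb}K^u(K\theta)^{\gamma-b}\frac{s!}{z_2}.$$

In $G_1$, let each ring have least flow in $[\theta,2\theta)$. The rings contribute at least $d^{-Cb}\theta^{\gamma-b}$ to the integral, and they determine $\theta$. This absorbs the factor $\theta^{\gamma-b}$ above. By Lemma 3.1 for $G_1$ and (3.1), the probability is at most
$$d^{Cb}K^{u+\gamma-b}\binom ds^{-1}\sum\frac{z_\rho}{z_1z_2}.$$
Up to $d^{O(b)}$, the last sum counts choices of cycles of $\rho$ for the smaller side. All cycles have length at least $2$. With $s'=\min(s,d-s)$, the count is therefore at most $\sum_{j\le s'/2}\binom{\lfloor d/2\rfloor}j\le d\binom ds^{1/2}$. ∎

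**Corollary 3.3.** *With probability $1-O(1/d)$:*

*(a) if a level set $\{h\ge\theta\}$ or its complement has $s'\le\sqrt d$ letters, then both have at least $cs'$ runs;*

*(b) $\max h\le\exp(C\log^4d)$.*

*Both statements also hold before the rows are closed.*

*Proof.* For (a), take $K=1$ and sum over $s'>C'b$, using $b\ge2$.

For (b), take $K$ to be a power of $2$ near $d^{C'}$, and $u=s'/\log^2d$. Then $K^u\le\binom ds^{1/2}$. So every dyadic window $[\theta,K\theta)$ contains more than $s'/\log^2d$ heights, where $s'$ is the size of the smaller side of the level $\theta$. Hence $O(\log^3d)$ consecutive windows contain all the heights. ∎

## 4. Comparison with a random graph

Fix $\rho$. Under the law $\mathbb Q$, let $\sigma$ be a uniform $d$-cycle and let the $u_x$ be independent and uniform on $(0,1)$. Let $P$ be the Markov chain that moves from $x$ to $\sigma x$ with probability $u_x$, and to $\rho\sigma x$ otherwise.

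A closed diagram with a circulation defines such a chain by $p_e=f_e/h_{\mathrm{source}(e)}$. Conversely, the stationary flow of the chain recovers $f$ up to scale. The reversed chain has transition probabilities $\check p_e=f_e/h_{\mathrm{target}(e)}$ and parameters $\check u_x$.

Let $U$ be a proper subset of the vertices. Use $(h_x,u_x)$ as coordinates for the two flows leaving $x\in U$, with Jacobian $h_x$, and solve the conservation equations on $U$. This gives
$$\prod_{x\in U}h_x^{-1}\,df=\frac{du\;d(\text{flows entering }U)}{\det(1-P_U)}.\tag{4.1}$$
When $U$ omits just one vertex $o$, it gives
$$\prod_xh_x^{-1}\,df=\frac{dh_o\,du}{\det(1-P_U)}.\tag{4.2}$$
Principal minors of $1-P$ are unchanged by reversal. So under $\mathbb Q$, given the graph, the $\check u_x$ are also independent and uniform. This is Sabot's lemma.

**Proposition 4.1.** *There is a fixed power $\Lambda_1$ of $\log d$ such that every event $\mathcal B$ depending on the closed diagram and on $u$, with $\mathbb Q(\mathcal B)\le e^{-\Lambda_1}$, has $\mathbb P(\mathcal B)=O(1/d)$.*

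*Proof.* Reveal the cycle $x_1,\ x_{j+1}=\sigma x_j$ in order, and put $V_j=\{x_1,\dots,x_j\}$. Let $r_j$ be the probability that the chain returns to $x_j$ without leaving $V_j$. Then
$$\det(1-P_{V_{d-1}})=\prod_{j<d}(1-r_j).$$
By Corollary 3.3(b) we may assume $1-r_j\ge u_{x_j}\ge e^{-\Lambda_0}$, where $\Lambda_0=\log^5d$. Put
$$q=1+1/\Lambda_0,\qquad F_j=\prod_{i\le j}\min\big((1-r_i)^{-1},e^{\Lambda_0}\big)^q.$$

Let $\alpha(x)$ be the probability of reaching $x_j$ from $x$ within $V_j$. Then $r_j=(1-u_{x_j})\alpha(\rho x_{j+1})$. Integrating over $u_{x_j}$ and then over $x_{j+1}$ gives
$$\mathbb E F_j\le\mathbb E\Big[F_{j-1}\Big(1+\frac{C\Lambda_0}{d-j}\sum_{y\notin V_j}\alpha(\rho y)\Big)\Big].$$

Fix the graph revealed so far. Feed independent standard exponential flows into all the edges entering $U=V_{j-1}$. By (4.1), the resulting flows have density
$$e^{-\text{total input}}\det(1-P_U)\prod_Uh_x^{-1},$$
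which is symmetric under reversal. So the outputs are standard exponentials independent of the $\check u_x$. They are also independent of $F_{j-1}$, which is a function of principal minors.

At most two edges lead from $U$ to $x_j$. Their expected total output, given $u$, is at least $\sum_{y\notin V_j}\alpha(\rho y)-1$. Therefore $\mathbb E[F_{j-1}\sum\alpha(\rho y)]\le3\,\mathbb EF_{j-1}$, and $\mathbb EF_{d-1}\le e^{C\Lambda_0\log d}$.

Now (3.1), (4.2) and Hölder's inequality give
$$\mathbb P(\mathcal B)\le e^{C\Lambda_0\log d}\,\mathbb Q(\mathcal B)^{1-1/q}+O(1/d).\qquad∎$$

## 5. The typical past

**Lemma 5.1.** *With probability $1-O(1/d)$, the closed diagram has the following properties.*

*(a) Every set $S$ with $\Lambda\le|S|\le d/2$ has at least $c|S|$ outgoing edges.*

*(b) A top interval with $a\le\sqrt d$ letters and a bottom interval with $b\le d/4$ letters share between $cab/d-\Lambda$ and $Cab/d+\Lambda$ letters.*

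*(c) For any fixed $C'$, at most $\Lambda$ letters lie on directed cycles of length at most $R=C'\log\log d$.*

*Proof.* We use Proposition 4.1. At the cost of a factor $d$, we may take $\sigma$ to be a uniform permutation.

(a) If $S$ violates the bound and $|S|=s$, then $|\sigma S\setminus S|\le cs$ and $|\rho S\setminus S|\le2cs$. A set is determined by $\rho S\setminus S$, by $S\setminus\rho S$, and by the at most $s/2$ cycles of $\rho$ that it contains. For small $c$, at most $\binom ds^{0.6}$ sets satisfy the second inequality. Each of them satisfies the first with probability at most $\binom ds^{-0.9}$.

(b) Reveal $\sigma$ along the top interval $A$. Each new letter is a $\rho^{\pm1}$-image of an earlier one with probability $O(a/d)$. So $|\sigma A\cap\rho^{-1}A|\le\Lambda$, with the required probability. Now reveal the bottom interval. Each step from outside $A$ reveals a fresh value of $\sigma$. It enters $A$ with probability at most $2a/d$ and at least $(a-\Lambda-e)/d$, where $e$ is the number of earlier entries. Apply Chernoff's bounds and a union bound over the intervals.

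(c) The expected number of families of $n\le\Lambda$ disjoint such cycles is at most $C^{Rn}/n!$. So a maximal disjoint family has at most $\Lambda$ members. Every short cycle lies within distance $R$ of this family. ∎

Let $V_*$ be a largest set of size at most $d/2$ with fewer than $(c/2)|V_*|$ outgoing edges, or the empty set if there is none. Then $|V_*|\le\Lambda$. By maximality, its complement $V_0$ spans a graph with Cheeger constant bounded below. Let $\bar h$ be the geometric mean of $h$ on $V_0$.

**Lemma 5.2.** *With probability $1-O(1/d)$, at most $\Lambda$ letters have $h_i\ge d^\varepsilon\bar h$, and for every cell $J$ and $1\le K\le d$,*
$$\#\{i\in J:h_i\le\bar h/K\}\le\Lambda(1+|J|K^{\varepsilon-2}).$$

*Proof.* Work under $\mathbb Q$, with a fixed graph satisfying Lemma 5.1.

Let $A\subset V_0$ with $|A|\le\Lambda_1^3$. Let $\theta$ be the electrical flow in $V_0$ from the uniform distribution of mass $|A|$ to $1_A$. The spectral gap gives $\|\theta\|_2^2\le C|A|$. Summing the lazy random walk gives
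$$\|\theta\|_\infty\le C\sum_t\min(1,e^{-ct}|A|^{1/2})\le C\log\log d.$$
We have $\sum_A\log(h_x/\bar h)=\sum_e\theta_e(\log p_e-\log\check p_e)$. Each of $u$, $1-u$, $\check u$, $1-\check u$ is a family of independent uniform variables, and the means cancel. Hölder's inequality gives
$$\mathbb E\exp\Big(t\sum_A\log(h_x/\bar h)\Big)\le e^{C|A|}\qquad(|t|\le c/\log\log d).\tag{5.1}$$
Put $n=\lceil\Lambda_1^2\rceil$ and $R=\lceil C'\log\log d\rceil$, with $C'$ large in terms of $\varepsilon$.

*Large heights.* From a letter with $h\ge d^\varepsilon\bar h$, follow the larger incoming edge backwards. For $R$ steps the heights stay above $d^{\varepsilon/2}\bar h$. For all but $\Lambda$ starting letters this gives a simple path in $V_0$. If the claim fails, there are $n$ disjoint such paths with $R$ letters each. By (5.1), this has probability at most
$$(d2^R)^n\exp\big(-Rn(c\varepsilon\log d/\log\log d-C)\big)\le e^{-n}.$$

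*Small heights.* Let $x_1,\dots,x_R$ and $x'_1,\dots,x'_R$ be the predecessors of $x$ in the two rows. For each $j$ we have $h_x\ge h_{x_j}\prod_iu_{x_i}$, and similarly in the bottom row. So
$$\frac{\bar h}{h_x}\le\prod_{j\le R}\big(u_{x_j}(1-u_{x'_j})\big)^{-1/2}\prod_{j\le R}\Big(\frac{\bar h^2}{h_{x_j}h_{x'_j}}\Big)^{1/(2R)}.$$
Let $A$ consist of $n$ letters at distance more than $2R$ from each other and from $V_*$. Apply Hölder's inequality so that the first product is raised to the power $2-\varepsilon/2$, and bound the second product by (5.1). This gives $\mathbb E\prod_A(\bar h/h_x)^{2-\varepsilon}\le\Lambda^n$.

Apart from $\Lambda$ letters near $V_*$, the cell $J$ splits into $\Lambda$ such separated classes. A class contains $m\ge n$ letters with $h\le\bar h/K$ with probability at most $(e|J|\Lambda K^{\varepsilon-2}/m)^n$. Take a union bound over cells and dyadic $K$, and apply Proposition 4.1. ∎

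**Proposition 5.3.** *Whp the past is **regular**, meaning that $\min f\ge d^{-3}$ and:*

- **(P1)** *$1\lesssim w_i\lesssim\sqrt d$ for all $i$, and $d/2\le w\le3d$.*
- **(P2)** *$\#\{i\in J:w_i\ge K\}\lesssim1+|J|/K^2$ for all cells $J$ and all $K>0$.*
- **(P3)** *A top interval $A$ and a bottom interval $B$ satisfy $|A\cap B|\lesssim1+|A|/\sqrt d+|A||B|/d$. If $|A|,|B|\ge d^{0.6}$, then $|A\cap B|\gtrsim|A||B|/d$.*
- **(P4)** *Every set $S$ with $|S|\le d/2$ has $\gtrsim|S|$ boundary edges.*

*Proof.* (P3) and (P4) follow from Lemma 5.1, by subdividing intervals and by connectedness. Outside a negligible event, the geometric mean of $l_ih_i$ over $V_0$ is bounded below. Since $L\le2d$, the arithmetic–geometric mean inequality gives $\bar h\ge c$. So Lemma 5.2 gives (P2). We prove (P1) in three steps, working with the rows not closed.

*Step 1: whp $\bar h\le d^{2\varepsilon}$.* Suppose not. By Lemma 5.2, at most $\Lambda$ letters have $w_i\ge d^{2/3}$, and the other $w_i$ sum to at most $d^{1-\varepsilon}$. Since $L\ge d$, some height is at most $\Lambda/d$.

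Let $K$ be a power of $2$ near a large power of $\log d$. By pigeonholing, there is a dyadic $\theta\in[d^{-1+\varepsilon/4},d^{-1+\varepsilon/2}]$ with the following property: $S=\{h<\theta\}$ has $s\le\Lambda$ letters, and at least half of them are lower than $\theta/K$.

Put $S_j=\{h<2^{-j}\theta\}$. When $S_j$ is nonempty, (2.3) shows that the flows on the edges meeting it range over a space of dimension
$$q_j=d-1-\dim S_j^c\ge|S_j|+b(S_j^c)/2-1.$$
There are at most $\Lambda^s$ possibilities for the sets $S_j$. For each, choose edge coordinates greedily, starting from the smallest $S_j$. By Corollary 3.3(a), the integral of $\prod_Sh_i^{-1}$ over the flows on edges meeting $S$ is at most
$$\Lambda^s\theta^{q_0-s}\max\prod_{j\ge1}2^{|S_j|-q_j}\le\Lambda^s\theta^{q_0-s}\min(1,K^{1-cs}).$$

Now fix those flows and let the others vary. Add $q_0$ directed cycles, independent on the edges meeting $S$, with coefficients in $[\theta/\Lambda,2\theta/\Lambda]$. The weight outside $S$ changes by a bounded factor. The new coordinates and the weight on $S$ contribute at least $\Lambda^{-s}\theta^{q_0-s}$.

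The resulting pasts have $w\le d^{1-\varepsilon/5}$. They have at most $\Lambda$ heights below $2\theta$, so each arises from at most $\Lambda^s$ pairs $(\theta,S)$. By (2.1), the event has probability at most
$$d^{-\varepsilon/5}\sum_s\Lambda^s\min(1,K^{1-cs}).$$
Here $\Lambda$ does not depend on $K$, so for large $K$ the sum is at most a power of $\log d$.

*Step 2: whp $\max w_i\lesssim\sqrt d$.* By (P2), at most $d^{C_1\varepsilon}$ letters have $w_i\ge\sqrt d$. Let $Y$ be the proportion of $I$ occupied by their top intervals. By Step 1, Lemma 5.2 and (2.2), we may choose $C_1$ so that $Y\le1-d^{-C_1\varepsilon}$ outside an event of probability $p_0=O(d^{-c})$.

Put $M=\lceil d^{3C_1\varepsilon}\rceil$, and let $p$ be the probability that $\max w_i\ge M\sqrt d$. Outside that event, $Y\lesssim d^{-1/2}$. Cut $I$ into $M$ equal pieces, choose one at random, and apply $\operatorname{diag}(M,1/M)$. The result again has law $\mathbb P$. If it has $\max w_i\ge M\sqrt d$, then the chosen piece meets an old letter with $w_i\ge\sqrt d$. Hence
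$$p\le\mathbb EY+3d^{-2C_1\varepsilon}\le p-d^{-C_1\varepsilon}(p-p_0)+4d^{-2C_1\varepsilon},$$
and so $p=O(d^{-c})$.

Now (P2) gives $w\lesssim d$ and $\sum w_i^2\lesssim d$. Bernstein's inequality gives $|L-w|\lesssim\sqrt d$ whp, so $d/2\le w\le3d$.

*Step 3: whp $\max h\le d^{5\varepsilon}$.* At most $\Lambda$ heights exceed $d^{3\varepsilon}$. For dyadic $\theta\ge2d^{3\varepsilon}$, let $\mathcal E=\{e:f_e\ge\theta\}$. Let $s$ be the number of letters it meets and $q$ its cycle rank. Let $K_s$ be a power of $2$ near $\Lambda'd^{\varepsilon/(2s)}$, where $\Lambda'$ is a large power of $\log d$.

If $\max h>d^{5\varepsilon}$, then for some $\theta$ with $s>0$, at least $s/2$ heights are $\ge K_s\theta$. Otherwise $s$ halves each time $\theta$ is multiplied by $K_s$, and it reaches zero at $\theta\le d^{4\varepsilon+o(1)}$.

Fix the flows outside $\mathcal E$, and put $S_j=\{h\ge2^j\theta\}$. Choose a spanning forest of $\mathcal E$ greedily, starting from the smallest $S_j$, and use the other edges as coordinates. By (2.3) and Corollary 3.3, the integral of the weight of these $s$ letters over the event is at most
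$$\Lambda^s\theta^{q-s}\max\prod_{j\ge1}2^{\dim S_j-|S_j|}\le\Lambda^s\theta^{q-s}K_s^{-cs}.$$

For comparison, subtract directed cycles from $f-\theta$ on $\mathcal E$ until its support is acyclic. This gives a flow with $\theta\le f\le Cs\theta$ on $\mathcal E$. A box of side $\theta/(q+1)$ around this flow has integral at least $\Lambda^{-s}\theta^{q-s}$. Pasts in the box have $w\le3d+1$, and each arises from at most $\Lambda^s$ pairs $(\theta,\mathcal E)$. By (2.1), the event has probability at most $\sum_s\Lambda^sK_s^{-cs}=O(d^{-c\varepsilon/2})$. ∎

Integrating (P2) gives the following bounds for letters of a cell $J$ that have $w_i\le V$:
$$\text{any }m\text{ of them have }\sum w_i\lesssim V+\sqrt{m|J|};\qquad\text{those with }w_i\ge K\text{ have }\sum w_i\lesssim V+|J|/K.\tag{5.2}$$

Let $\tau_i$ and $\beta_i$ be the conditional means of the left endpoints of the top and bottom intervals of $i$. Outside a negligible event, all the true endpoints are within $\lesssim\sqrt d$ of their means. A row interval of mean length $D\ge d^{0.6}$ contains $\lesssim D$ and $\gtrsim D$ letters.

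Call a letter *wide* if $w_i\ge W:=d^{1/2-2\eta}$. There are $\lesssim d^{4\eta}$ wide letters.

**Lemma 5.4.** *Whp no orbit passes through two wide letters consecutively.*

*Proof.* Cut $I$ into $M=\lceil d^{8\eta}\rceil$ pieces. As in Step 2, it suffices to prove the claim for a random piece. Discard the pieces within $2d/\sqrt M$ of an end of $I$.

Call a letter of $I$ *low* if $w_i\ge W/(2M)$. Call a low letter *short* if $\beta_i$ is within $3d/M$ of $\tau_i$ or of an end. By (P2) and (P3), applied to $O(M)$ cells, there are $\lesssim Md^{2\eta}$ short letters.

If the claim fails for a piece, some orbit passes from a low letter $a$ to a low letter $b$ at a point of that piece. Moreover, either $b$ is short, or the orbit continues into a low letter $b'$. The first passage requires $|\beta_a-\tau_b|\lesssim\sqrt d$. By (P2), each low letter has $\lesssim1$ possible low predecessors and $\lesssim 1$ possible low successors.

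Choose a top interval of mean length $\gtrsim d$ avoiding $a,b,b'$. Intersect it with the two bottom gaps determined by $a$. For one of the two cells, the sum of its widths enters the offset between $a$ and $b$ with coefficient $\pm1$. This sum is log-concave, with variance $\gtrsim d/\sqrt M$ by (P1) and (P3). A log-concave density is bounded by a constant over its standard deviation. So the passage has probability $\lesssim(w_a+w_b)M^{1/4}/\sqrt d$.

If $b$ is not short, use the three bottom gaps determined by $a$ and $b$. Two of the three cell sums enter the two offsets through a unimodular matrix. All three gaps have length $\gtrsim d/M$, and at least two have length $\gtrsim d/\sqrt M$. So both passages occur with probability $\lesssim(w_a+w_b)(w_b+w_{b'})M^{3/4}/d$.

Sum these bounds, using Cauchy–Schwarz and $\sum w_i^2\lesssim d$. The expected number of failing pieces is $\lesssim M^{3/4}d^\eta\le Md^{-\eta}$. ∎

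## 6. Decay of correlations

In this section a regular past is fixed, and the $l_i$ are independent exponentials. Put
$$\ell=d^{1/2-\eta},\qquad\Delta=d^{1-\eta},\qquad N=\lceil d^{\eta/100}\rceil,\qquad\delta=d^{-\eta/3},\qquad h_*=\max h_i.$$

Let $\Gamma$ be the graph made of the two rows, as disjoint paths, with a rung joining the two copies of $i$ whenever $l_ih_i\ge1$. Call $l$ *typical* if it satisfies the cell estimate in (2.2), all endpoints are within $\lesssim\sqrt d$ of their means, and $\Gamma$ has Cheeger constant $\gtrsim1$.

Atypical $l$ have negligible probability. To check the last condition, consider a pair $(S,S')$ of subsets of the two paths that cuts $r$ path edges. There are at most $4(2d)^r$ such pairs. By Chernoff's bound we may assume that each cuts at least $|S\triangle S'|/10-(r+1)\log^2d$ rungs. In the diagram, each of $S$ and $S'$ has at most $r+2|S\triangle S'|$ boundary edges. Now apply (P4).

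### The noisy flow

The *noisy flow* moves vertically. Whenever it reaches $I$, it jumps along $I$, modulo $L$, by an independent uniform $\xi\in[-\ell,\ell]$. It preserves area. Let $\kappa$ be the law of a sum of $\lceil\log^2d\rceil$ independent exponential times of mean $T_1=d^{C_2\varepsilon}$.

**Lemma 6.1.** *Let $C_2$ be large and $l$ typical. Start the noisy flow at any point. Its law at time $t+s$, where $t\ge2h_*$ and $s$ has law $\kappa$, is negligibly close in total variation to normalized area.*

*Proof.* Let $\mathcal R$ be the transition operator for one exponential time. After time $t$ and one exponential time, the law has density at most $d^C$. So it suffices to show $\|\mathcal RF\|\le\|F\|/2$ for $F\in L^2(X)$ of mean zero.

Put $U=\mathcal RF$, and let $U^\pm$ be its limits on $I$ from above and below. Inside the rectangles $U-T_1\partial_yU=F$, and $U^-(y)=\mathbb EU^+(y+\xi)$. Thus $\|\partial_yU\|\le2\|F\|/T_1$ and
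$$\int_I\operatorname{Var}_\xi U^+(y+\xi)\,dy=-2\int_XU\,\partial_yU\le4D,\qquad D:=\|F\|^2/T_1.$$

Let $\bar U$ be the average of $U^+$ on blocks of length about $\ell/4$. Then
$$\|U^\pm-\bar U\|_{L^2(I)}^2+\ell\sum(\text{jumps of }\bar U)^2\le CD,\qquad\|\bar U\circ T-\bar U\|^2_{L^2(I)}\lesssim D.$$
Each top or bottom interval meets fewer than $\ell$ blocks. So the squared oscillations of $\bar U$ over these intervals sum to $O(D)$.

The values of $\bar U$ at the left endpoints define a function on $\Gamma$. Its energy is $\lesssim D$, since letters with a rung have $l_i\gtrsim1$. Cheeger's inequality and $l_ih_i\lesssim1$ now give $\|U\|^2\lesssim D$. Take $C_2$ large. ∎

### Straightening noisy orbits

For $y\in I$, let $i_0,i_1,\dots$ be the successive letters of its orbit, and put $t_j=h_{i_0}+\dots+h_{i_{j-1}}$. Call the itinerary *admissible* if:

- $\beta_{i_0}$ is at distance at least $\Delta$ from the ends $0$ and $w$;
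- when $i_1$ is wide, the same holds for $\beta_{i_1}$, and $i_2$ is not wide.

Call it *good* if it is admissible and $t_j\ge\sqrt j$ for $N_0\le j\le N$. Here $N_0=\lceil d^{C_3\varepsilon}\rceil$ with $C_3$ large, so that $\sqrt{N_0}\ge h_*+2$.

Let $\mathcal N(i)$ consist of $\beta_i$ and all $\beta_j$ with $j$ wide and $|\tau_j-\beta_i|\le d^{0.6}$. By (P2), $|\mathcal N(i)|\lesssim1$. Call $i$ and $i'$ *related* if $\mathcal N(i)$ and $\mathcal N(i')$ come within $\Delta$ of each other. The letters related to a given one have $\sum w_{i'}\lesssim\Delta$.

A *noisy itinerary* is an itinerary of the noisy flow, with one change: if $i_1$ is wide, the second jump repeats the first. To *start in $i$* means to use the measure $\mathrm{Prob}(dl)\,dy$, normalized, with $y$ in the top interval of $i$. Pairs of orbits are started in the same way, with a common $l$ and independent noises.

**Lemma 6.2.** *Start in any letter, or in any two unrelated letters. Identify all outcomes in which an itinerary is inadmissible. Then the laws of the true and the noisy itineraries $(i_0,\dots,i_N)$ differ by at most $\delta$ in total variation. Under either law, "admissible but not good" has probability at most $\delta$.*

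*Proof.* We treat two starting letters $i,i'$; the case of one is contained in the argument. Reveal the first itinerary and then the second. Stop as soon as one is seen to be inadmissible. Also stop upon reaching a new letter $j$, other than a wide $i_1$, if:

- $\beta_j$ is within $\Delta$ of an end, of $\mathcal N(i)\cup\mathcal N(i')$, or of $\beta_{j'}$ for an earlier letter $j'$; or
- $\beta_j$ is within $d^{0.6}$ of $\tau_{j'}$ for a wide letter $j'$.

Call a stop of the latter two kinds a *collision*.

Consider the noisy process for typical $l$. Apart from the initial steps covered by admissibility, it meets no wide letter before stopping. At each step, the landing point has conditional density $O(1/\ell)$ on $\lesssim1$ intervals of length at most $4\ell$. Here we count the passage through a wide $i_1$ as part of the first step.

Each such interval meets $\lesssim\ell$ letters. By (P3), $\lesssim N\ell d^{-\eta}$ of them cause a collision. By (5.2), their total width is $\lesssim\ell N^{1/2}d^{-\eta/2}$. So a collision occurs with total probability $\lesssim N^{3/2}d^{-\eta/2}$.

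Also by (5.2), there is $K\lesssim1$ such that each step reaches a non-wide letter with $w_j\ge K$ with conditional probability at most $1/2$. For large $C_3$, the inequalities $t_j\ge\sqrt j$ therefore fail before the stopping time with negligible probability.

Now fix a stopped outcome and the jumps. We change $l$ so that the true orbits have this outcome. Choose a top interval of mean length $\gtrsim d/N$ containing no visited letter. The letters that have been exited cut the bottom row into gaps. For each gap, change its length by the jump at its right end minus the jump at its left end, assigning jump $0$ to the ends of $I$. Do this by rescaling the widths in the cell where the gap meets the chosen top interval.

Each gap that needs changing has length $\gtrsim\Delta$, because of the stopping rule and the repeated jump. So its cell has $m\gtrsim\Delta/N$ letters. The changes sum to zero, so the top intervals of visited letters do not move. The bottom interval of each exited letter moves by its jump. Thus the true orbits from the same starting points have the prescribed outcome.

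This change of variables is injective. In one cell, it multiplies the widths by $1+t$ with $|t|\lesssim\ell/m$. The Jacobian times the ratio of densities is
$$(1+t)^{m-1}\exp\Big(-t\sum l_jh_j\Big).$$
By (2.2), its logarithm is $\lesssim\ell/\sqrt m$ in absolute value. The sum over all cells is $\lesssim N^{3/2}d^{-\eta/2}$.

So the true probability of each stopped outcome is at least $1-o(\delta)$ times its noisy probability restricted to typical $l$. Both laws have total mass $1$, and the lemma follows. ∎

### Correlations

A *signal* is a family $\nu=(\nu_i)$ of signed measures on the intervals $[0,h_i]$, not depending on $l$. Write $|\nu_i|$ for the total variation and put $\|\nu\|^2=d^{-1}\sum w_i|\nu_i|^2$. Call $\nu$ *centered* if $\sum w_i\nu_i([0,h_i])=0$.

**Proposition 6.3.** *Let $\nu,\nu'$ be signals with $\nu'$ centered. Let $\chi$ be a function supported in $[5h_*,N^{1/10}]$ with $|\chi|\le1$. Put*
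$$K(y)=1_{\mathrm{good}}(y)\sum_{j\le N}\iint(\kappa*\chi)(t_j+s'-s)\,\nu_{i_0}(ds)\,\nu'_{i_j}(ds').$$
*Then $\mathbb E\big|d^{-1}\int_IK\big|\le N^{-1}\|\nu\|\|\nu'\|$.*

*Proof.* Normalize both norms to $1$. Consider the noisy process for typical $l$, conditioned on an admissible beginning. By Lemma 6.1, for $0\le s\le h_*$,
$$\mathbb E\sum_{j\ge0}\int(\kappa*\chi)(t_j+s'-s)\,\nu'_{i_j}(ds')=\Big(\int\chi\Big)\frac{\sum l_i\nu_i'([0,h_i])}{\operatorname{area}X}\tag{6.1}$$
up to a negligible error. This holds for any signal of polynomial size in place of $\nu'$.

Put $Z=N^8$. Call $i$ *rare* if $|\nu'_i|>Z$ or $w_i>Z$. Rare letters have $\sum w_i\lesssim d/Z$. We split $\nu'$ into its parts on rare and on other letters.

*The rare part.* Let $k_j$ be the average of $(\kappa*|\chi|)(t_j+s'-s)$ for the normalized variation measures of $\nu_{i_0}$ and $\nu'_{i_j}$. By Lemma 6.2 and (6.1), from any starting letter,
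$$\mathbb E\Big[1_{\mathrm{good}}\sum_{j\le N,\ i_j\text{ rare}}k_j\Big]\lesssim N/Z+N\delta.$$
Since $T$ preserves length, $\mathbb E\,d^{-1}\int_I\sum_{j\le N}|\nu'_{i_j}|^2=N+1$. By Cauchy–Schwarz, the rare part contributes $\lesssim N^{-3}$.

*The other part.* Now $|K|\le2NZ|\nu_{i_0}|$. Expand $\mathbb E(d^{-1}\int K)^2$ over pairs of starting letters. Related pairs contribute $\lesssim(NZ)^2\Delta/d$, by Schur's test. For unrelated pairs, Lemma 6.2 lets us use noisy itineraries, with total error $O((NZ)^2\delta)$.

Given $l$, the two noisy itineraries are independent. Letters that are not rare have height at least $1/Z$. So the infinite sum in (6.1) is $\lesssim NZ^2$, and on good itineraries its terms with $j>N$ are negligible. The collision estimate holds for each typical $l$. By (6.1), each of the two conditional expectations is therefore
$$\lesssim|\nu_{i_0}|\Big(N\Big|d^{-1}\sum_{i\text{ not rare}}l_i\nu'_i([0,h_i])\Big|+NZ^2\delta\Big).$$
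The normalized sum has mean $\lesssim Z^{-1/2}$, by centering, and variance at most $Z/d$. So the second moment is $\lesssim N^{-6}$. ∎

## 7. Proof of the theorem

Put $a_t=\operatorname{diag}(t,1/t)$, and let $\|v\|_t$ be the Hodge norm of $v\in H^1(X,\mathbb R)$ at $a_tX$. Fix $2\le k\le d^\varepsilon$. Let $E$ be the sum of the Oseledets spaces of $\lambda_1,\dots,\lambda_k$. It is isotropic. Let $E^0\subset E$ be the sum of those of $\lambda_2,\dots,\lambda_k$. It is symplectically orthogonal to $\operatorname{Re}\omega$.

A *segment of scale $t$* is a random segment $I\subset X$ such that $a_t(X,I)$ has law $\mathbb P$. Different segments are chosen independently given $X$. Let $\gamma_i$ be the loop that crosses rectangle $i$ and closes along $I$, and put $v_i=v(\gamma_i)$.

**Lemma 7.1.** *(a) In the coordinates $v_i$, the space $E$ depends only on the past.*

*(b) For a segment of scale $1$, whp $d^{-C}\|v\|_1\le\max|v_i|\le d^C\|v\|_1$ for all $v$.*

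*(c) For each $t\ge1$, whp $\|v\|_t\ge c\,d^{-1}\|v\|_1$ for all $v\in E$.*

*Proof.* (a) Surfaces with the same past are related by a piecewise affine map preserving $\operatorname{Im}\omega$. For nearby widths use a common triangulation, and in general compose such maps. After applying $a_t$ with $t\le1$, the map remains uniformly quasiconformal. So the two Hodge norms stay comparable as $t\to0$. The space $E$ is defined by decay rates as $t\to0$.

(b) By (2.2) and (P1), the discs of radius $d^{-8}$ about the zeros are embedded and disjoint. They avoid $I$ and the midlines of the rectangles. Outside these discs, a harmonic form is bounded pointwise by $d^C$ times its Hodge norm. This gives the upper bound.

The class $v$ is Poincaré dual to the combination of the sides of the polygon with coefficients $\pm v_i$. Push this cycle off the discs. Its mass is then at most $d^C\max|v_i|$. Pairing it with harmonic forms gives the lower bound.

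(c) Extend $E$ to a Lagrangian, and choose a Hodge-orthonormal basis of the latter. Use the Poincaré duals as the $a$-cycles of a real symplectic basis. The period matrix $\Omega$ is holomorphic on the Teichmüller disc of $X$, and the Hodge form on the Lagrangian is $(\operatorname{Im}\Omega)^{-1}$. So $\operatorname{tr}\operatorname{Im}\Omega$ is a positive harmonic function with value $g$ at $X$.

By the mean value property, it exceeds $d^2$ at $a_tr_\theta X$ for a set of rotation angles $\theta$ of measure $O(1/d)$. For $n_s=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$ with $0\le s\le1$, the point $a_tn_sX$ is at bounded distance from $a_tr_\theta X$, where $|\theta|=\arctan s$. The map $n_s$ preserves $E$, as in (a), and preserves the law of $X$. Average over $s$. ∎

### Cocycles

A segment $I$ and a class $v$ define an additive function $\Phi$ on paths, as follows. Join both ends of the path to $I$ by the downward vertical flow, close up along $I$, and evaluate $v$ on the resulting loop. Let $\Phi_t(z)$ be the value on the vertical path of length $t$ from $z$.

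This is a continuous $L^2$ cocycle over $\varphi_t$, where $X$ now carries normalized area. Put $\Phi[\chi]=-\int\chi'(t)\Phi_t\,dt$. By the spectral theorem there is a measure $\mathfrak s$ on $\mathbb R$ with $\|\Phi[\chi]\|^2=\int|\hat\chi|^2d\mathfrak s$. Define
$$A(t)=\int\frac{1-e^{-t^2\xi^2}}{2\xi^2}\,\mathfrak s(d\xi),\qquad B(t)=tA'(t)=t^2\int e^{-t^2\xi^2}\,\mathfrak s(d\xi).$$
These are quadratic forms in $v$. The function $A(t)$ increases, $A(t)/t^2$ decreases, and $B\le2A$. Moreover $A(t)$ is comparable to $\sup_{s\le t}\|\Phi_s\|^2$, with absolute constants. We write $A_\Psi$ for the same quantity for another cocycle $\Psi$.

For $s<\min h_i$ we have $\|\Phi_s\|^2=s\sum l_iv_i^2/\operatorname{area}X$. Together with Lemma 7.1(b), this shows that for a segment of scale $t_0$, whp,
$$A(t_0),\quad\max|v_i|^2,\quad\|v\|_{t_0}^2\quad\text{agree up to factors }d^{O(1)}.\tag{7.1}$$

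Below, estimates hold simultaneously for all $v\in E^0$. We obtain this by applying Markov's inequality to an orthonormal basis, which is affordable because $k\le d^\varepsilon$.

**Lemma 7.2.** *Let $\Psi$ be an additive function on paths, linear in $v\in E^0$ and equal to $v$ on loops, whose vertical cocycle is $L^2$-continuous. Let $I$ be a segment of scale $t$, independent of $\Psi$ given $X$. Let $G(z)$ be the value of $\Psi$ on the vertical path from the base of the rectangle of $z$ to $z$. Whp,*
$$\|G\|^2+|I|^{-1}\int_I|\Psi_{h(y)}(y)|^2dy\lesssim A_\Psi(t).$$
*If also $\Psi$ vanishes on the subsegments of $I$, then the function $\Phi$ defined by $I$ satisfies $|A_\Phi(s)^{1/2}-A_\Psi(s)^{1/2}|\lesssim A_\Psi(t)^{1/2}$ for all $s$.*

*Proof.* Rescale so that $t=1$. With $U=\int_0^1\Psi_r\,dr$,
$$\Psi_s=\int_0^s\Psi_1\circ\varphi_r\,dr+U-U\circ\varphi_s.$$
The expected mean square of $U$ on $I$ is $\|U\|^2$, and all return times are $\lesssim1$. This gives the first claim. Under the additional hypothesis, $\Phi_s=\Psi_s+G-G\circ\varphi_s$, which gives the second. ∎

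From now on put $M=N^{1/100}$.

**Proposition 7.3.** *There is an absolute constant $C_0$ with the following property. Let $\Phi$ be defined by a segment $I^+$ of scale $t_0$, and let $t\ge d^{C_0}M^3t_0$. Whp, for all $v\in E^0$,*
$$B(Mt)=MB(t)+O(M^{-3/2})A(t),\qquad A(Mt)=A(t)+(M-1)B(t)+O(M^{-3/2})A(t).$$

*Proof.* Rescale so that $t=M^3$ and $t_0\le d^{-C_0}$. Take an independent segment $I$ of scale $1$. Letters now refer to $I$.

*Step 1: expressing $\Phi$ by signals.* The vertical sides of the rectangles of $I^+$ have total length $\lesssim dt_0$, and each of these rectangles has area $\lesssim1$. So whp $I$ lies inside one of them, which is not adjacent to an end of $I^+$. Then $\Phi$ vanishes along $I$, and with $G$ as in Lemma 7.2,
$$\Phi_s=G\circ\varphi_s-G+\sum v_i.\tag{7.2}$$
The sum runs over the letters whose upper end is reached within time $s$.

Let $\mathfrak d$ record the letter and the height of the left endpoint of $I^+$, and the number of rectangles that $I^+$ crosses. The past and $\mathfrak d$ determine the heights and the order of the strands of $I^+$ in all rectangles. They also determine the homotopy classes of the loops made from $I^+$, $I$ and vertical segments within rectangles.

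Ignoring the two incomplete end strands therefore replaces $G$ by a function $G^0(i,s)$ of the letter and the height. This function is determined by the past, $\mathfrak d$ and $v$. The difference $G-G^0$ is supported on a set of area $\lesssim\sqrt d\,t_0$, and by (7.1) it is bounded by $d^CA(1)^{1/2}$. For large $C_0$ its norm is below $d^{-100}A(1)^{1/2}$, and we ignore it.

Define signals $\nu^1_i=v_i\delta_{h_i}$ and $\nu^2_i=G^0(i,s)\,ds$, where $\delta_{h_i}$ is a point mass. By (7.2), $\Phi[\chi]$ is a sum over passages through rectangles: in each passage, $\chi$ is integrated against $\nu^1$ and $-\chi'$ against $\nu^2$.

We may condition on $\mathfrak d$ as well as on the past, and still treat the widths as independent exponentials, at the cost of a factor $d^{2\varepsilon}$ in probabilities. To see this, put $R=d/t_0$. Given $l$, the density of $\mathfrak d$ is at most
$$\frac{l_il_{i'}}{R\cdot\operatorname{area}X}\le\frac{\Lambda w_iw_{i'}}{dR},$$
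where $i$ and $i'$ are the first and last rectangles. Restrict to those $\mathfrak d$ for which the $w_j$ along $I^+$ sum to at most $d^\varepsilon R$. On this set the majorant has total mass at most $\Lambda d^\varepsilon$. The restriction holds whp, by the following inequality with $k=1$.

For nonnegative quadratic forms $Q_i$ on a space of dimension $k$,
$$\sum l_iQ_i\ge\theta\sum w_iQ_i\quad\text{with probability at least }1-4k\theta.$$
This is Markov's inequality for the relative trace of the terms with $l_i<2\theta w_i$. Apply it on $E$ with $\theta=d^{-4\varepsilon}$, which Lemma 7.1(a) allows. With Lemma 7.2, it gives whp
$$\|\nu^1\|^2+\|\nu^2\|^2\lesssim A(1)\qquad(v\in E^0).\tag{7.3}$$

*Step 2: correlations.* Let $\chi_0$ be the tent function on $[0,2]$ with integral $1$. Put $F=\Phi[\chi_0]$ and $\tilde F=\Phi[\kappa*\chi_0]$, and let $\mathcal K(s)=\langle\tilde F,\tilde F\circ\varphi_s\rangle$. Let $s_0=d^{C_4\varepsilon}$ with $C_4$ large. We claim that for any fixed $\psi$ supported in $[s_0,M^5]$ with $|\psi|\le1$, whp
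$$\Big|\int\psi\,\mathcal K\Big|\le N^{-1/3}A(1).\tag{7.4}$$

The integral equals $\langle F,H\rangle$, where $H=\Phi[\kappa*\chi]$, $\chi=\check\kappa*\psi*\chi_0$, and $\check\kappa$ is the reflection of $\kappa$. Up to a negligible error, $\chi$ is supported in $[5h_*+2,\,2M^5]$. Also $\|H\|\le CM^5A(1)^{1/2}$.

Split $F=F_1+F_2+F_3$ according to the itinerary of the base point of each passage:

- $F_1$ collects the good itineraries;
- $F_2$ collects those that are admissible, not good, and have $t_N\ge h_*+2$;
- $F_3$ collects the rest.

At each point, $F_1$ has at most $N_0+1$ terms and $F_2$ has at most $N+1$. By Cauchy–Schwarz, Lemma 6.2 and (7.3), whp $\|F_1\|^2\lesssim A(1)$ and $\|F_2\|^2\lesssim N\delta A(1)$. Hence $\|F_3\|^2\lesssim A(1)$.

By Lemma 5.4, $F_3(z)=0$ unless the vertical segment of length $d^{C\varepsilon}$ around $z$ meets $I$ within $2\Delta$ of an end, or crosses $I$ at least $N$ times. For fixed $X$ and $z$, this has probability $\lesssim\Delta/d+1/N$. The function $H$ does not depend on $I$. So whp
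$$|\langle F_2+F_3,H\rangle|\lesssim M^5N^{-1/2}A(1).$$

Up to a negligible error, $\langle F_1,H\rangle$ is a bounded multiple of a sum of four expressions as in Proposition 6.3. It remains to center the signals in $H$ by subtracting multiples of $ds$. For $\nu^2$ this changes nothing, since it is integrated against a derivative. For $\nu^1$ it changes $H$ by a constant of size at most $M^5|d^{-1}\sum w_iv_i|$.

Now $\sum l_iv_i=0$ on $E^0$, because $\sum l_i\gamma_i$ is dual to $\operatorname{Re}\omega$. On $E$, the variance of $d^{-1}\sum(l_i-w_i)v_i$ is $\lesssim d^{-1/2}\|\nu^1\|^2$. So whp the constant is $\lesssim M^5d^{-1/4}A(1)^{1/2}$.

Apply Proposition 6.3 to pairs from a basis of $E$ orthonormal for $\|\nu^1\|^2+\|\nu^2\|^2$, and use (7.3). Whp $|\langle F_1,H\rangle|\lesssim N^{-1}A(1)$. This proves (7.4).

*Step 3: linearity of $B$.* Let $M^3\le r\le M^4$. Since $0\le1-|\hat\kappa\hat\chi_0|^2\lesssim\xi^2$,
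$$\Big|B(r)-\frac r{2\sqrt\pi}\int\mathcal K(s)e^{-s^2/4r^2}ds\Big|\lesssim r^{-2}A(r)\le M^{-6}A(M^3).$$
On $|s|\le s_0$, replace the Gaussian by $1$. This costs $\lesssim A(1)/r$. The range $s_0\le|s|\le M^5$ is controlled by (7.4), and the rest is negligible. Therefore
$$|B(r)-\alpha r|\lesssim M^{-3}A(M^3),\qquad\alpha=\frac1{2\sqrt\pi}\int_{|s|\le s_0}\mathcal K(s)\,ds.$$
We need this only for $r=M^3$, for $r=M^4$, and integrated against $dr/r$ over $[M^3,M^4]$. These three applications of (7.4) prove the proposition. ∎

### Growth or decay

Call $v$ *growing at $t$* if $B(t)\ge M^{-2}A(t)$. Proposition 7.3 gives two alternatives.

1. If $v$ is growing at $t$, then $B(Mt)=(1+O(M^{-1/2}))MB(t)$, and $v$ is growing at $Mt$.
2. If $v$ is not growing at $t$, then $A(Mt)\le(1+2/M)A(t)$.

Let $D$ be the least power of $M$ exceeding $d^{C_0+3}M^3$. For $0\le j\le j_0$, take a segment $I_j$ of scale $D^{2j}$, with associated $\Phi^j$, $A_j$ and $B_j$. The constant $j_0$ is chosen below.

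**Lemma 7.4.** *Whp, every nonzero $v\in E^0$ is growing for some $\Phi^j$ with $j<j_0$, at some power of $M$ in $[D^{2j+1},D^{2j+3}]$.*

*Proof.* Put $t_1=D^{2j+1}$ and $t_2=D^{2j+3}$. Suppose $v$ is not growing for $\Phi^j$ in this range. The range contains boundedly many powers of $M$, so
$$A_j(t_2)-A_j(t_1)\le CA_j(t_1)/M.$$

Let $U$ be the average of $\Phi^j_s$ over $0\le s\le Mt_1$. On a path from $z$ to $z'$, put $\Psi=\Phi^j+U(z')-U(z)$. The spectral measure of $\Psi$ is at most $\min(1,4(Mt_1\xi)^{-2})\,\mathfrak s$. Treating $|\xi|\ge1/t_1$ and $|\xi|<1/t_1$ separately gives
$$A_\Psi(t_2)\le C\big(A_j(t_2)-A_j(t_1)\big)+CM^{-2}A_j(t_1)\le CA_j(t_1)/M.$$

Consider the vertical strip over $I_{j+1}$ during the times $|s|\le2Mt_1$. It meets a zero or an end of $I_j$ with probability $O(dM/D)$. Otherwise $\Phi^j$ vanishes along $I_{j+1}$ and $U$ is constant on it. Lemma 7.2 then gives
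$$A_{j+1}(D^{2j+3})\le M^{-1/2}A_j(D^{2j+1}).$$

If this holds for all $j<j_0$, then (7.1) gives
$$\|v\|^2_{D^{2j_0}}\le d^CD^2M^{-j_0/2}\|v\|_1^2.$$
For a large constant $j_0$, this contradicts Lemma 7.1(c). ∎

### Conclusion

Let $t=M^J$ with $J=\lceil d^{c_1}\rceil$. Choose $c_1>0$ so small that $J\le M^{1/2}$, and that whp Proposition 7.3 holds for all the $\Phi^j$ at all the relevant powers of $M$ up to $M^4t$.

Let $v\in E^0$ be nonzero, and take $j$ from Lemma 7.4. Growth begins at a scale $d^{O(1)}$. There $B_j=d^{O(1)}\|v\|_1^2$, by (7.1). Growth then persists by alternative 1. So
$$A_j(t)=d^{O(1)}\,t\,\|v\|_1^2,\qquad A_j(M^4t)\ge\tfrac12B_j(M^4t)\ge\tfrac14M^2A_j(t).$$

Take one more segment, of scale $t$, with associated function $\tilde A$. Whp it lies inside a single rectangle of each $I_j$. Lemma 7.2 gives
$$\tilde A(t)\lesssim A_j(t),\qquad M^8\tilde A(t)\ge\tilde A(M^4t)\ge A_j(t).$$
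By (7.1) we conclude that, whp,
$$d^{-C}\sqrt t\,\|v\|_1\le\|v\|_t\le d^C\sqrt t\,\|v\|_1\qquad\text{for all }v\in E^0.$$

On the exceptional event we still have $t^{-1}\|v\|_1\le\|v\|_t\le t\|v\|_1$. The expected logarithm of the Hodge determinant of $a_t$ on the invariant bundle $E^0$ is $(\lambda_2+\dots+\lambda_k)\log t$. Since $\log d/\log t=O(1/J)$,
$$\frac{\lambda_2+\dots+\lambda_k}{k-1}=\frac12+O(d^{-c})\qquad(2\le k\le d^\varepsilon).$$

Finally, $\lambda_k$ lies between $\lambda_2$ and the average of $\lambda_{k+1},\dots,\lambda_{2k}$. Both are $\frac12+O(d^{-c})$ when $2k\le d^\varepsilon$. This proves the theorem. ∎

## References

- [Ag] A. Aggarwal, *Large genus asymptotics for volumes of strata of Abelian differentials*, J. Amer. Math. Soc. 33 (2020).
- [AEZ] J. Athreya, A. Eskin, A. Zorich, *Right-angled billiards and volumes of moduli spaces of quadratic differentials on $\mathbb{CP}^1$*, Ann. Sci. Éc. Norm. Supér. 49 (2016).
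- [AV] A. Avila, M. Viana, *Simplicity of Lyapunov spectra: proof of the Zorich–Kontsevich conjecture*, Acta Math. 198 (2007).
- [Bu] A. Bufetov, *Limit theorems for translation flows*, Ann. of Math. 179 (2014).
- [CMSZ] D. Chen, M. Möller, A. Sauvaget, D. Zagier, *Masur–Veech volumes and intersection theory on moduli spaces of Abelian differentials*, Invent. Math. 222 (2020).
- [EKMZ] A. Eskin, M. Kontsevich, M. Möller, A. Zorich, *Lower bounds for Lyapunov exponents of flat bundles on curves*, Geom. Topol. 22 (2018).
- [EKZ] A. Eskin, M. Kontsevich, A. Zorich, *Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichmüller geodesic flow*, Publ. Math. IHÉS 120 (2014).
- [Fo] G. Forni, *Deviation of ergodic averages for area-preserving flows on surfaces of higher genus*, Ann. of Math. 155 (2002).
- [Ka] A. Kappes, *Lyapunov exponents of rank 2-variations of Hodge structures and modular embeddings*, arXiv:1303.1088.
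- [KZ] M. Kontsevich, A. Zorich, *Lyapunov exponents and Hodge theory*, arXiv:hep-th/9701164.
- [Mi] M. Mirzakhani, *Growth of Weil–Petersson volumes and random hyperbolic surfaces of large genus*, J. Differential Geom. 94 (2013).
- [RS] H. Rajabzadeh, P. Safaee, *Nondegeneracy of the spectrum of the twisted cocycle for interval exchange transformations*, arXiv:2309.05175.
- [Sa] C. Sabot, *Random walks in random Dirichlet environment are transient in dimension $d\ge3$*, arXiv:0811.4285.
- [Ve] W. Veech, *Gauss measures for transformations on the space of interval exchange maps*, Ann. of Math. 115 (1982).
- [Yu] F. Yu, *Eigenvalues of curvature, Lyapunov exponents and Harder–Narasimhan filtrations*, Geom. Topol. 22 (2018).
- [Zo] A. Zorich, *Deviation for interval exchange transformations*, Ergodic Theory Dynam. Systems 17 (1997).
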